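\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,enumitem,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\vf{{\varphi}}
\def\NE{\operatorname{NE}}
\def\NW{\operatorname{NW}}
\def\SE{\operatorname{SE}}
\def\SW{\operatorname{SW}}

\title[Exponential mixing for the MME in dispersing billiards]{A short proof of exponential mixing for the measure of maximal entropy of dispersing billiard maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Demers and Korepanov proved that, under a condition of sparse recurrence to singularities, the measure of maximal entropy of a finite horizon dispersing billiard map has polynomial decay of correlations and satisfies an almost sure invariance principle. We give a short proof of a stronger result: correlations of H\"older observables decay exponentially, and the invariance principle holds with rate $o(n^p)$ for every $p>0$.

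The proof rests on the observation that the itineraries which touch a singularity curve at their middle time carry at most half of the topological entropy. It needs no growth lemma, no invariant manifolds and no bound on the frequency of grazing collisions.
\end{abstract}

\maketitle

\section{Introduction}

The collision map $T$ of a dispersing billiard on the two-torus is uniformly hyperbolic, but grazing collisions make it discontinuous and its derivative unbounded. Its smooth invariant measure is well understood. Sinai~\cite{Si70} proved that this measure is mixing, and Young~\cite{Y98} that the rate is exponential. We refer to~\cite{CM06} for the general theory.

The measure of maximal entropy (MME) has a shorter history. Suppose that the horizon is finite, write $\cM_n$ for the family of domains of continuity of $T^n$, and put
\begin{equation}\label{eq:h}
 h=\lim_{n\to\infty}\frac1n\log\#\cM_n\in(0,\infty).
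\end{equation}
Baladi and Demers~\cite{BD20} showed that no invariant measure has entropy above $h$. Under the \emph{sparse recurrence} condition $h>s_0\log2$, where $s_0$ bounds the frequency of nearly grazing collisions, they proved that exactly one measure $\mu_0$ has entropy $h$, and that it is Bernoulli. Without that condition, Carrand~\cite{Ca} has obtained existence of an MME, and Climenhaga and Day~\cite{CD26} existence, uniqueness and mixing.

A rate of mixing was found by Demers and Korepanov~\cite{DK}. They showed that if $h>s_0\log4$, then correlations of H\"older observables are $O(n^{-h/(s_0\log2)+2+\varepsilon})$ for every $\varepsilon>0$, and that if $h>s_0\log8$, then an almost sure invariance principle holds. We know of no other proof of a rate. Whether the rate is exponential is Problem~8.1 in the recent survey~\cite{DL26}.

Here we give a much shorter proof of the theorems of~\cite{DK}, and it yields the exponential rate. The polynomial bound in~\cite{DK} comes from measuring the \emph{distance} from an orbit to the singularities, which is hard to control because $T$ can stretch a curve of length $\delta$ to length $\sqrt\delta$. We ask only whether the set of points with a given itinerary from time $-m$ to time $m$ \emph{touches} a singularity curve. There are about $e^{2hm}$ such itineraries. Along a singularity curve, the possible pasts occupy at most about $e^{hm}$ intervals, and so do the possible futures. Two such families of intervals have only about $e^{hm}$ intersecting pairs. Thus touching is exponentially rare. Itineraries which do not touch can be glued together, by an elementary argument about quadrants in the plane.

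Several ingredients are borrowed. The plan of counting prime words and passing to a renewal shift is that of~\cite{DK}. The finite coding is the one used in~\cite{BD20,CD26}, and the connectedness of its cylinders, which we reprove, is in~\cite[Section~3]{BD20}. The principle that obstructions of small entropy lead to a good Markov model goes back to Hofbauer~\cite{Ho79} and was developed by Buzzi~\cite{Bu05,Bu09} and Climenhaga~\cite{Cl18}. Our Proposition~\ref{prop:tail} is an argument of this kind. The picture of a singularity as a monotone curve in the plane of pasts and futures is familiar from the literature on pruning fronts; see~\cite{Ha93}. Sections~\ref{sec:symbolic} and~\ref{sec:final} use classical arguments of Gurevich~\cite{Gu70}, Kendall and Sinai. What we believe to be new are Propositions~\ref{prop:bad} and~\ref{prop:glue}.

Section~\ref{sec:setting} lists the facts that we use and states the results. Section~\ref{sec:cylinders} contains the geometry and the counting. In Section~\ref{sec:symbolic} we show that $\mu_0$ is a renewal process with exponential tails, and in Section~\ref{sec:final} we deduce the theorems.

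\section{Setting and Statement of Results}\label{sec:setting}

Place on $\mathbb T^2$ finitely many disjoint closed convex scatterers, with $C^3$ boundaries of positive curvature. A particle moves freely between them and reflects elastically. We assume \emph{finite horizon}: every trajectory has a collision which is not tangential. A collision is described by the usual coordinates $(r,\vf)$ of~\cite{CM06}, arc length and angle of reflection. The space $M$ of collisions is a finite union of cylinders, and $T\colon M\to M$ is the collision map.

\subsection{Singularities, hyperbolicity and complexity}

Let $\cS_0=\{\vf=\pm\pi/2\}$ and, for $n\ge1$, let $\cS_{\pm n}=\bigcup_{k=0}^nT^{\mp k}\cS_0$. These sets are closed, and $\cM_{\pm n}$ is the finite family of connected components of $M\setminus\cS_{\pm n}$. The set $M'=M\setminus\bigcup_{n\in\bZ}\cS_n$ is invariant and dense.

We unroll each cylinder of $M$ into a strip $\bR\times[-\pi/2,\pi/2]$. A \emph{cell} of $\cM_{\pm n}$ is a connected component of the lift of an element of $\cM_{\pm n}$. A curve is \emph{increasing} or \emph{decreasing} if it is the graph of a continuous and strictly increasing or strictly decreasing function $\vf(r)$.

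We use four classical facts, in which $n\ge1$. Each has a mirror image under time reversal, which exchanges $T$ with $T^{-1}$, $\cM_n$ with $\cM_{-n}$, and increasing with decreasing.

\begin{enumerate}[label=(F\arabic*),ref=F\arabic*]
\item\label{F:cont} \emph{Continuation of singularities} \cite[Section~4.9]{CM06}. Every point of $\cS_n\setminus\cS_0$ lies on a decreasing curve in $\cS_n$ which joins $\{\vf=\pi/2\}$ to $\{\vf=-\pi/2\}$. Every cylinder of $M$ contains such a curve. In particular, cells are bounded open planar sets which project injectively to $M$.

\item\label{F:sides} \emph{One step of the dynamics} \cite[Section~4.9]{CM06}. The map $T$ sends each cell $D$ of $\cM_1$ diffeomorphically onto a cell of $\cM_{-1}$, and extends to a homeomorphism of the closures. The boundary of $D$ is a finite union of compact arcs, called \emph{sides}. Each side is decreasing or lies in $\cS_0$, and its image is increasing or lies in $\cS_0$.\footnote{The sets $\cS_{\pm1}$ are finite graphs with monotone edges. One obtains the sides by subdividing the edges of $\partial D$ at the preimages of the vertices of $\partial(TD)$.}

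\item\label{F:hyp} \emph{Hyperbolicity} \cite[Section~4.4]{CM06}. There are $C_e>0$ and $\Lambda>1$ such that if $v=(dr,d\vf)\ne0$ is a vector at a point outside $\cS_n$ and $dr\,d\vf\ge0$, then $DT^nv$ has finite positive slope and $\|DT^nv\|\ge C_e\Lambda^n\|v\|$.\footnote{This is often stated for a narrower cone. One iterate takes $\{dr\,d\vf\ge0\}$ into that cone and shortens vectors by at most a bounded factor, since the entries of $DT$ have the same sign and are bounded away from zero.}

\item\label{F:comp} \emph{Linear complexity} (Bunimovich, see \cite[Lemma~5.2]{C01}). At most $O(n)$ curves of $\cS_n$ meet at any point. Hence there is $K$ such that each point lies in the closure of at most $Kn$ cells of $\cM_n$.
\end{enumerate}

\subsection{Statement of main results}

Let $\mu_0$ be the MME. All that we use about it is the following:
\begin{equation}\label{eq:mu}
 \text{$\mu_0$ is invariant and mixing,}\qquad h_{\mu_0}(T)=h,\qquad \mu_0(M')=1.
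\end{equation}
Under sparse recurrence, and so under the hypotheses of~\cite{DK}, this is contained in \cite[Theorems~2.4 and~2.6]{BD20}. For an arbitrary finite horizon table it follows from the preprint~\cite{CD26}.\footnote{The last property follows from the first two. The measure has no atoms and each set $\cS_0\cap T^{-n}\cS_0$, $n\ge1$, is finite, so $\mu_0(\cS_0)=0$ by Poincar\'e recurrence.}

For $\gamma\in(0,1]$, the norm $|u|_{C^\gamma}$ of $u\colon M\to\bR$ is the sum of $\sup|u|$ and the $\gamma$-H\"older constant of $u$.

\begin{thm}\label{thm:decay}
For every $\gamma\in(0,1]$ there are $C>0$ and $\theta\in(0,1)$ such that, for all $u,v\in C^\gamma(M)$ and $n\ge0$,
\[
 \biggl|\int u\;v\circ T^n\,d\mu_0-\int u\,d\mu_0\int v\,d\mu_0\biggr|\le C|u|_{C^\gamma}|v|_{C^\gamma}\,\theta^n .
\]
\end{thm}

\begin{defn}
A process $S_n$ satisfies the \emph{almost sure invariance principle} (ASIP) with rate $o(n^p)$ if it can be coupled with a Brownian motion $W_t$, possibly of zero variance, so that $S_n-W_n=o(n^p)$ almost surely.
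\end{defn}

\begin{thm}\label{thm:ASIP}
If $v$ is H\"older and $\int v\,d\mu_0=0$, then the process $\sum_{k=0}^{n-1}v\circ T^k$ on $(M,\mu_0)$ satisfies the ASIP with rate $o(n^p)$ for every $p>0$.
\end{thm}

\subsection{Discussion of the relation with \texorpdfstring{\cite{DK}}{[DK]}}

Theorems~\ref{thm:decay} and~\ref{thm:ASIP} contain Theorems~2.1 and~2.6 of~\cite{DK}. They also give the super-polynomial decay of \cite[Corollary~2.3]{DK}, without the conjecture of bounded complexity assumed there.

The proof in~\cite{DK} uses the growth lemmas of~\cite{BD20}, the sharp bound $\#\cM_n\le Ce^{hn}$, Sinai's fundamental theorem and mixing of the smooth measure. From these it builds a magnet rectangle with preperiodic boundary and a tree of unstable leaves. None of this is needed to pass from~\eqref{eq:mu} to our theorems, and we use no result of~\cite{DK}. Theorem~\ref{thm:decay} follows from~\eqref{eq:h}, (\ref{F:cont})--(\ref{F:comp}), \eqref{eq:mu} and textbook ergodic theory. For Theorem~\ref{thm:ASIP} we also quote a general ASIP for towers, as does~\cite{DK}.

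\section{Billiard coding}\label{sec:cylinders}

We single out a family of words, called blocks, which can be concatenated freely, and we show that few of them are indecomposable. In this section $C$ denotes constants which depend only on the table.

\subsection{Cells and words}

For a point $p$ of the plane, let $\NE(p)$, $\NW(p)$, $\SE(p)$ and $\SW(p)$ be the four closed quadrants with vertex $p$. Call a planar set \emph{u-convex} if with any two points $p,q$ it contains the (possibly empty) rectangle $\NE(p)\cap\SW(q)$. Call it \emph{s-convex} if with any $p,q$ it contains $\SE(p)\cap\NW(q)$.

\begin{lemma}\label{lem:cells}
Let $A$ be a cell of $\cM_n$ and $B$ a cell of $\cM_{-m}$, with $m,n\ge1$. Then $A$ is u-convex, $B$ is s-convex, and $A\cap B$ is connected with diameter at most $C\Lambda^{-\min\{m,n\}}$.
\end{lemma}

\begin{proof}
If $p,q\in A$ and $\NE(p)\cap\SW(q)$ contained a point of $\cS_n$, then the decreasing curve through this point given by~\eqref{F:cont} would separate $p$ from $q$. So $A$ is u-convex. Symmetrically, $B$ is s-convex.

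Let $p,q\in A\cap B$. By symmetry we may assume that $q\in\NE(p)$, so the rectangle $\Pi=\NE(p)\cap\SW(q)$ lies in $A$. An s-convex set is closed under coordinatewise maximum and minimum. Therefore $z\mapsto\min\{\max\{z,p\},q\}$ maps $B$ onto a connected subset of $\Pi\cap B$ which contains $p$ and $q$. This proves connectedness. Finally, $T^n$ maps the segment from $p$ to $q$ to an increasing curve in a cell of $\cM_{-1}$. Such a curve has bounded length, so $|p-q|\le C\Lambda^{-n}$ by~\eqref{F:hyp}.
\end{proof}

Our alphabet is the finite set $\cP$ of connected components of $M\setminus(\cS_1\cup\cS_{-1})$. We fix one lift of each letter, and so regard letters as planar sets and points of $M'$ as points of the plane. For $x\in M'$, let $x_k$ be the letter containing $T^kx$. The words $x_{[i,j]}=x_i\cdots x_j$ with $x\in M'$ are \emph{admissible}, and $\cL_n$ is the set of admissible words of length $n$.

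For $n\ge0$, let $A_n(x)$ and $B_n(x)$ be the cells of $\cM_{n+1}$ and $\cM_{-n-1}$ which contain $x$. By Lemma~\ref{lem:cells}, $A_0(x)\cap B_0(x)=x_0$. The lifted diffeomorphism $T\colon A_0(x)\to B_0(Tx)$ depends only on $x_0$ and $x_1$, and
\begin{equation}\label{eq:step}
 T\bigl(A_{n+1}(x)\bigr)=A_n(Tx)\cap B_0(Tx),\qquad
 T\bigl(A_0(x)\cap B_n(x)\bigr)=B_{n+1}(Tx).
\end{equation}
Indeed, by Lemma~\ref{lem:cells}, both sides of the first identity are the component of $B_0(Tx)\setminus\cS_{n+1}$ containing $Tx$. The second identity is its mirror image.

By induction, $A_n(x)$ depends only on $x_{[0,n]}$ and $B_m(x)$ only on $x_{[-m,0]}$. Conversely, for $-m\le k\le n$ the set $T^k(A_n(x)\cap B_m(x))$ is connected and misses $\cS_1\cup\cS_{-1}$, so it lies in one letter. Hence for $x,y\in M'$,
\begin{equation}\label{eq:cyl}
 y_{[-m,n]}=x_{[-m,n]}\quad\Longleftrightarrow\quad y\in A_n(x)\cap B_m(x).
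\end{equation}
In particular, a point of $M'$ is determined by its sequence of letters, and
\begin{equation}\label{eq:count}
 \#\cL_n\le\#\cP\cdot\#\cM_n=e^{hn+o(n)}.
\end{equation}

\subsection{Bad words and blocks}

A \emph{tip} of $A=A_n(x)$ is a point $a\in\overline A$ such that $A\subset\SE(a)$ or $A\subset\NW(a)$. There are exactly two tips, the upper left and lower right corners of the smallest coordinate rectangle containing $\overline A$. Indeed, by u-convexity $A$, and hence $\overline A$, contains with $(r,\vf)$ and $(r',\vf')$ also $(\min\{r,r'\},\max\{\vf,\vf'\})$. Apply this to a leftmost and a topmost point of $\overline A$ to get the first corner. The second is similar. Symmetrically, $B=B_m(x)$ has two tips, at the lower left and upper right.

\begin{defn}
Let $w=x_{[-m,m]}$ be an admissible word, and let $A=A_m(x)$ and $B=B_m(x)$. These cells depend only on $w$. We say that $w$ is
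\begin{itemize}
\item \emph{regular} if $\overline A\cap\overline B$ is contained in the open set $x_0$;
\item a \emph{cross} if no tip of $A$ lies in $\overline B$ and no tip of $B$ lies in $\overline A$;
\item \emph{bad} if it is not regular or not a cross.
\end{itemize}
\end{defn}

\begin{defn}
Fix $L\ge1$. A \emph{block} of \emph{duration} $|w|=n\ge1$ is an admissible word $w=w_{[-L,n+L]}$ such that
\begin{itemize}
\item its \emph{source} $w_{[-L,L]}$ and its \emph{target} $w_{[n-L,n+L]}$ are crosses;
\item every $j\in[0,n]$ is the center of a regular subword of $w$.
\end{itemize}
If the target of $w$ equals the source of $w'$, their \emph{product} is the word obtained by overlapping $w$ and $w'$ along these $2L+1$ letters. A block is \emph{prime} if it is not a product of two blocks.
\end{defn}

The rest of this section proves four propositions. The first two are geometric, and the last two are combinatorial.

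\begin{prop}\label{prop:bad}
There are at most $C(m+1)\,\#\cL_{m+1}$ bad words of length $2m+1$.
\end{prop}

\begin{prop}\label{prop:glue}
The product of two blocks is admissible, and hence is a block.
\end{prop}

\begin{prop}\label{prop:prime}
Every block is a product of prime blocks in exactly one way.
\end{prop}

\begin{prop}\label{prop:tail}
For every large enough $L$, the number of prime blocks of duration $n$ is $O(e^{0.95hn})$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:bad}}

We may assume that $m\ge1$ and fix the letters $x_{-1},x_0,x_1$. Put $N=\#\cL_{m+1}$. By~\eqref{eq:cyl}, the word $x_{[-m,m]}$ is determined by $A=A_m(x)$ and $B=B_m(x)$. It is also determined by $A^+=A_{m-1}(Tx)$ and $B$. Each of these three cells takes at most $N$ values.

The cells $A$ have at most $2N$ tips in total, and by~\eqref{F:comp} each tip lies in $\overline B$ for at most $K(m+1)$ cells $B$. The same holds with $A$ and $B$ exchanged. So at most $4K(m+1)N$ words are not crosses.

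If the word is not regular, then $\overline A\cap\overline B$ meets the boundary of $A_0(x)$ or of $B_0(x)$. By symmetry and~\eqref{F:sides}, it is enough to count the words for which $\overline A\cap\overline B$ meets a given side $S$ of $A_0(x)$. Extend $T$ to $\overline{A_0(x)}$ as in~\eqref{F:sides}. For such a word, by~\eqref{eq:step}, the following subsets of $S$ intersect:
\[
 I(A^+)=T^{-1}\bigl(TS\cap\overline{A^+}\bigr),\qquad J(B)=S\cap\overline B .
\]

Both are subarcs of $S$, possibly single points. To see this, let $z\in S$ lie strictly between $p,q\in J(B)$, with $p$ to the left of $q$. There are $p',q'\in B$ arbitrarily close to $p,q$ with $q'\in\SE(p')$. This is clear if $S$ is decreasing. If $S\subset\cS_0$, choose the appropriate one of $p',q'$ first, and the other still closer to $\cS_0$. The rectangles $\SE(p')\cap\NW(q')$ lie in $B$ and come arbitrarily close to $z$, so $z\in J(B)$. The mirror argument applies to $TS\cap\overline{A^+}$.

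When two compact subarcs of $S$ intersect, one of them contains the left endpoint of the other. Each of our two families has at most $N$ left endpoints. By~\eqref{F:comp}, any point lies in $I(A^+)$ for at most $K(m+1)$ cells $A^+$, and in $J(B)$ for at most $K(m+1)$ cells $B$. So there are at most $2K(m+1)N$ pairs $(A^+,B)$ whose arcs intersect. \qed

\subsection{Proof of Proposition~\ref{prop:glue}}

\begin{lemma}\label{lem:tips}
If $x_{[-L,n+L]}$ is a block, then no tip of $A_{n+L}(x)$ lies in $\overline{B_L(x)}$.
\end{lemma}

\begin{proof}
For $0\le j\le n$ write $A^j=A_{n+L-j}(T^jx)$ and $B^j=B_{L+j}(T^jx)$. The target of the block is a cross, so no tip of $A^n$ lies in $\overline{B^n}$. It is therefore enough to show that if $j<n$ and $a\in\overline{B^j}$ is a tip of $A^j$, then $Ta$ lies in $\overline{B^{j+1}}$ and is a tip of $A^{j+1}$.

Since $j$ is the center of a regular subword, $a\in\overline{A^j}\cap\overline{B^j}\subset x_j$. So $T$ is a diffeomorphism near $a$, and $Ta\in\overline{A^{j+1}}\cap\overline{B^{j+1}}$ by~\eqref{eq:step}. Suppose that $Ta$ is not a tip. Being open and connected, $A^{j+1}$ then contains a point $q$ in the interior of $\NE(Ta)$ or of $\SW(Ta)$. By u-convexity, it contains the open rectangle with opposite corners $Ta$ and $q$.

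Take a short segment of slope $1$ centered at $a$. By~\eqref{F:hyp} its image is an increasing curve through $Ta$, and so meets that rectangle. By~\eqref{eq:step}, the segment meets $A^j$. This is impossible, because $A^j$ lies in the interior of $\SE(a)$ or of $\NW(a)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Write the two blocks as $y_{[-m-L,L]}$ and $x_{[-L,n+L]}$, where $x,y\in M'$ and $x_{[-L,L]}=y_{[-L,L]}$. Put
\[
 A=A_L(x)=A_L(y),\quad B=B_L(x)=B_L(y),\quad A'=A_{n+L}(x)\subset A,\quad B'=B_{m+L}(y)\subset B.
\]
It suffices to show that the open set $A'\cap B'$ is not empty. It then contains a point of $M'$, which by~\eqref{eq:cyl} spells the product.

By Lemma~\ref{lem:tips}, close to the two tips of $A'$ we can choose $a,b\in A'\setminus B$ with $x\in\SE(a)\cap\NW(b)$. Since $B$ is s-convex and contains $x$, the quadrants $\NW(a)$ and $\SE(b)$ miss $B$. By the mirror image of this argument, there are $c,d\in B'$ such that $\SW(c)$ and $\NE(d)$ miss $A$.

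Two quadrants of adjacent types, such as $\NW(a)$ and $\NE(d)$, can meet only if one contains the vertex of the other. That does not happen here, since $a,b\in A$ and $c,d\in B$. Hence the sets
\[
 \NW(a)\cup A'\cup\SE(b)\qquad\text{and}\qquad\SW(c)\cup B'\cup\NE(d)
\]
can meet only in $A'\cap B'$. In a large square, the first set contains a path from the upper left corner to the lower right corner, and the second contains a path joining the other two corners. These paths intersect.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:prime}}\label{ssec:prime}

Let $w$ be a block of duration $n$. For $j\in[0,n]$, let $\rho_j$ be the least $m$ for which $w_{[j-m,j+m]}$ is regular. Call $t\in[0,n]$ a \emph{cut time} of $w$ if
\begin{equation}\label{eq:cut}
 w_{[t-L,t+L]}\text{ is a cross,}\qquad\text{and}\qquad\rho_j\le L+|j-t|\quad\text{for all }j.
\end{equation}
By the definition of a block, $0$ and $n$ are cut times, and $t\in(0,n)$ is a cut time exactly when both $w_{[-L,t+L]}$ and $w_{[t-L,n+L]}$ are blocks.

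If $s<s'$ are cut times, then $w_{[s-L,s'+L]}$ is a block. Its cut times are those of $w$ in $[s,s']$, because for $t\in[s,s']$ and $j\notin[s,s']$ the inequality in~\eqref{eq:cut} follows from the one for $s$ or $s'$. So cutting $w$ at all its cut times gives a factorization into primes, and there is no other. \qed

\subsection{Proof of Proposition~\ref{prop:tail}}

By~\eqref{eq:count} and Proposition~\ref{prop:bad}, there is $C_0\ge1$, independent of $L$, such that for all $\ell$,
\begin{equation}\label{eq:gap}
 \#\cL_\ell\le C_0e^{1.2h\ell},\qquad\#\{\text{bad words of length }\ell\}\le C_0e^{0.6h\ell}.
\end{equation}
Let $w$ be a prime block of duration $n$ and length $N=n+2L+1$. For each $t\in(0,n)$, condition~\eqref{eq:cut} fails. Either $w_{[t-L,t+L]}$ is not a cross, or $m=L+|j-t|<\rho_j$ for some $j$, and then $w_{[j-m,j+m]}$ is a subword of $w$ which is not regular. In both cases, $t$ is covered by a bad subword of length greater than $2L$.

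Take a minimal family of these subwords which covers $1,\dots,n-1$, and number it from left to right. The odd-numbered members are pairwise disjoint, and so are the even-numbered ones. So $w$ contains $k\le N/(2L)$ disjoint bad subwords of total length at least $(n-1)/2$.

Their positions can be chosen in at most $\binom N{2k}$ ways. Given the positions, we apply~\eqref{eq:gap} to the $k$ bad subwords and to the $k+1$ gaps. The number of prime blocks of duration $n$ is thus at most
\[
 \sum_{2k\le N/L}\binom N{2k}C_0^{2k+1}\,e^{1.2hN-0.3h(n-1)}
 \le C_0\,(eC_0L)^{N/L}\,e^{1.2hN-0.3h(n-1)} .
\]
This is $O(e^{0.95hn})$ once $(eC_0L)^{1/L}\le e^{0.05h}$. \qed

\section{Symbolic model}\label{sec:symbolic}

For $x\in M'$ and $j\in\bZ$, let $\rho_j\le\infty$ be the least $m$ for which $x_{[j-m,j+m]}$ is regular. Define the \emph{cut times} of $x$ by~\eqref{eq:cut}, with $x$ in place of $w$ and $j$ ranging over $\bZ$. Just as in Section~\ref{ssec:prime}, if $s<s'$ are cut times of $x$, then $x_{[s-L,s'+L]}$ is a block whose cut times are those of $x$ in $[s,s']$.

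\begin{lemma}\label{lem:positive}
As $L\to\infty$, $\mu_0\{x:0\text{ is a cut time of }x\}\to1$.
\end{lemma}

\begin{proof}
The partition $\cP$ is generating. By~\eqref{eq:mu} and the Shannon--McMillan--Breiman theorem, for almost every $x$ the cylinder of the word $x_{[0,2m]}$ has measure at most $e^{-1.5hm}$ for all large $m$. By~\eqref{eq:gap}, the cylinders of bad words of length $2m+1$ which are this small have total measure $O(e^{-0.3hm})$. By the Borel--Cantelli lemma, almost surely only finitely many of the words $x_{[0,2m]}$ are bad. The same holds for $x_{[-2m,0]}$. So almost surely $\rho_j\le|j|$ for all but finitely many $j$.

It also follows, by invariance, that $\mu_0\{x_{[j-m,j+m]}\text{ is bad}\}\to0$ as $m\to\infty$, for each $j$. Hence almost surely every $\rho_j$ is finite, and so $\sup_j(\rho_j-|j|)<\infty$. Moreover, $x_{[-L,L]}$ is a cross with probability tending to $1$.
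\end{proof}

Fix $L$ large enough for Proposition~\ref{prop:tail}, and such that for some cross $c$ the set
\[
 Y=\{x\in M':0\text{ is a cut time of }x,\ x_{[-L,L]}=c\}
\]
has positive measure. Consider the directed graph whose finitely many vertices are the crosses of length $2L+1$, and whose edges are the prime blocks, each leading from its source to its target. By Propositions~\ref{prop:glue} and~\ref{prop:prime}, paths in this graph correspond bijectively to blocks. A \emph{loop} is a path from $c$ to $c$ with no other visit to $c$. Let $\cR$ be the set of loops, and put
\[
 F(s)=\sum_{R\in\cR}e^{-s|R|}.
\]

\begin{lemma}\label{lem:loops}
$F(h)\le1$, and $F(s)<\infty$ for some $s<h$.
\end{lemma}

\begin{proof}
Different sequences of loops give different admissible words. So for $s>h$, by~\eqref{eq:count},
\[
 \sum_{k\ge1}F(s)^k\le\sum_{n\ge1}e^{-sn}\,\#\cL_{n+2L+1}<\infty .
\]
Hence $F(s)<1$, and $F(h)\le1$ by monotone convergence.

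For vertices $a,b$, let $G_{ab}(s)$ be the sum of $e^{-s|w|}$ over the edges $w$ from $a$ to $b$. By Proposition~\ref{prop:tail}, it is finite and continuous for $s>0.95h$. Let $V$ be the set of vertices other than $c$ which lie on some loop, and let $G(s)$ be the matrix $(G_{ab}(s))_{a,b\in V}$. Then
\begin{equation}\label{eq:F}
 F(s)=G_{cc}(s)+\sum_{a,b\in V}G_{ca}(s)\Bigl(\sum_{k\ge0}G(s)^k\Bigr)_{ab}G_{bc}(s).
\end{equation}
Given $a,b\in V$, one fixed initial path and one fixed final path complete every path from $a$ to $b$ within $V$ to a loop. Since $F(h)<\infty$, the series $\sum_kG(h)^k$ converges, so $G(h)$ has spectral radius less than $1$. The same is true of $G(s)$ for $s$ close to $h$, and then~\eqref{eq:F} is finite.
\end{proof}

Let $\tau$ be the first return time to $Y$, let $T_Y=T^\tau$, and let $\nu=\mu_0(\,\cdot\mid Y)$. For almost every $x\in Y$ the word $\xi(x)=x_{[-L,\tau(x)+L]}$ is a loop, of duration $\tau(x)$.

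\begin{thm}\label{thm:renewal}
Under $\nu$, the loops $\xi_k=\xi\circ T_Y^k$, $k\in\bZ$, are independent, and $\nu(\xi_k=R)=e^{-h|R|}$ for all $R\in\cR$. Moreover, $\int e^{\beta\tau}\,d\nu<\infty$ for some $\beta>0$.
\end{thm}

\begin{proof}
Put $p_R=\nu(\xi=R)$. Since $F(h)\le1$, Jensen's inequality and Kac's formula give
\[
 H_\nu(\xi)=-\sum_Rp_R\log p_R\le\sum_Rp_R\,h|R|=\frac h{\mu_0(Y)},
\]
with equality only if $p_R=e^{-h|R|}$ for all $R$. The sequence $(\xi_k(x))$ determines $x$, so $\xi$ is a generator of finite entropy for $T_Y$. By Abramov's formula and~\eqref{eq:mu},
\[
 \frac h{\mu_0(Y)}=h_\nu(T_Y)=H_\nu(\xi_0\mid\xi_1,\xi_2,\dots)\le H_\nu(\xi).
\]
So both inequalities are equalities. The first gives the law of $\xi$. The second shows that $\xi_0$ is independent of $(\xi_k)_{k\ge1}$, and by stationarity all the $\xi_k$ are independent. Finally, $\int e^{\beta\tau}\,d\nu=F(h-\beta)$ is finite for small $\beta$ by Lemma~\ref{lem:loops}.
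\end{proof}

\section{Proof of Theorems~\ref{thm:decay} and~\ref{thm:ASIP}}\label{sec:final}

What remains is standard, and we include it for completeness. The constants $C>0$ and $\theta\in(0,1)$ may change from line to line.

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
We begin with Kendall's renewal theorem. Let $q_k=\nu(T^{-k}Y)$. By Theorem~\ref{thm:renewal}, $\sum_{k\ge0}q_kz^k=(1-\int z^\tau d\nu)^{-1}$ for $|z|<1$, and $\int z^\tau d\nu$ is holomorphic in a disc of radius greater than $1$. So $Q(z)=\sum_{k\ge0}(q_k-\mu_0(Y))z^k$ extends meromorphically to that disc. By mixing, its coefficients tend to $0$. Thus $(1-|z|)Q(z)\to0$ as $|z|\uparrow1$, and $Q$ has no pole on the unit circle. Therefore
\begin{equation}\label{eq:kendall}
 |q_k-\mu_0(Y)|\le C\theta^k .
\end{equation}

Next, let $f$ be a measurable function of $(x_k)_{k\le0}$ and $g$ a measurable function of $(x_k)_{k\ge0}$, both bounded by $1$. Let $t^\pm(x)=\min\{i\ge0:T^{\pm i}x\in Y\}$. Then
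\begin{equation}\label{eq:wait}
 \mu_0(t^\pm=i)=\mu_0(Y)\,\nu(\tau>i)\le C\theta^i .
\end{equation}
Put $f_i=f\,1_{\{t^+=i\}}$ and $g_j=g\,1_{\{t^-=j\}}$. The functions $f_i\circ T^{-i}$ and $g_j\circ T^j$ vanish outside $Y$. On $Y$, the first depends only on $(\xi_k)_{k<0}$ and the second only on $(\xi_k)_{k\ge0}$. Since the loops are independent and identically distributed, for $i+j\le n$ we get
\[
 \int f_i\;g_j\circ T^n\,d\mu_0
 =\int(f_i\circ T^{-i})\,(g_j\circ T^j)\circ T^{n-i-j}\,d\mu_0
 =\frac{q_{n-i-j}}{\mu_0(Y)}\int f_i\,d\mu_0\int g_j\,d\mu_0 .
\]
Sum over $i,j\le n/3$ using~\eqref{eq:kendall}, and bound the remaining terms by~\eqref{eq:wait}. This gives
\begin{equation}\label{eq:alpha}
 \biggl|\int f\;g\circ T^n\,d\mu_0-\int f\,d\mu_0\int g\,d\mu_0\biggr|\le C\theta^n,
\end{equation}
with constants independent of $f$ and $g$.

Now let $|u|_{C^\gamma},|v|_{C^\gamma}\le1$ and $m=\lfloor n/4\rfloor$. By~\eqref{eq:cyl} and Lemma~\ref{lem:cells}, there are functions $u_m,v_m$ of $x_{[-m,m]}$, bounded by $1$, which differ from $u,v$ on $M'$ by at most $C\Lambda^{-\gamma m}$. The theorem follows from~\eqref{eq:alpha} with $f=u_m\circ T^{-m}$, $g=v_m\circ T^m$ and $n-2m$ in place of $n$.
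\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ASIP}]
Let $\Delta=\{(\omega,\ell):\omega\in\cR^\bZ,\ 0\le\ell<|\omega_0|\}$ be the tower over the Bernoulli shift with weights $e^{-h|R|}$, with its natural map $\sigma$ and invariant probability. Let $\Delta^+$ be the one-sided tower, obtained by forgetting $(\omega_k)_{k<0}$. We use the following special case of \cite[Theorem~2.1]{K18}.

\smallskip
\emph{Consider a tower over a one-sided Bernoulli shift on a countable alphabet, whose roof depends only on $\omega_0$ and has an exponential moment. Let $v^+$ be a bounded function on it with mean zero. Suppose that $v^+$ varies by $O(\theta^s)$, with $\theta<1$, among points which share $\ell$ and $\omega_0,\dots,\omega_s$. Then its Birkhoff sums satisfy the ASIP with rate $o(n^p)$ for every $p>0$.}
\smallskip

Each $z\in\Delta$ spells a two-sided sequence of letters, all of whose subwords are admissible by Proposition~\ref{prop:glue}. The closures of the corresponding sets in~\eqref{eq:cyl} shrink to a point $\pi(z)\in M$. By Theorem~\ref{thm:renewal}, $\pi$ is a measure-theoretic isomorphism from $(\Delta,\sigma)$ to $(M,T,\mu_0)$. Let $v\in C^\gamma(M)$ and $\tilde v=v\circ\pi$. By Lemma~\ref{lem:cells}, $\tilde v$ varies by $O(\Lambda^{-\gamma m})$ among points whose letters agree on $[-m,m]$.

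We pass to $\Delta^+$ by Sinai's coboundary argument. Fix a loop, and let $z^*$ be $z$ with every $\omega_k$, $k<0$, replaced by this loop. Put $\chi(z)=\sum_{k\ge0}\bigl(\tilde v(\sigma^kz)-\tilde v(\sigma^kz^*)\bigr)$ and
\[
 v^+(z)=\tilde v(z)-\chi(z)+\chi(\sigma z)
 =\tilde v(z^*)+\sum_{k\ge0}\Bigl(\tilde v(\sigma^{k+1}z^*)-\tilde v\bigl(\sigma^k(\sigma z)^*\bigr)\Bigr).
\]
In both series the $k$th term is $O(\Lambda^{-\gamma k})$. So $\chi$ is bounded, and $v^+$ is a bounded function on $\Delta^+$ with mean zero. Among points which share $\ell$ and $\omega_0,\dots,\omega_s$, the term $\tilde v(z^*)$ varies by $O(\Lambda^{-\gamma s})$, and the terms with $k\le s/2$ vary by $O(\Lambda^{-\gamma(s-k)})$. Hence $v^+$ varies by $O(\Lambda^{-\gamma s/2})$, and the quoted theorem applies. The Birkhoff sums of $\tilde v$ and $v^+$ differ by at most $2\sup|\chi|$, so the ASIP holds for $\tilde v$, and therefore for $v$.
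\end{proof}

\begin{thebibliography}{CM06}

\bibitem[BD20]{BD20} V.~Baladi and M.~F. Demers, \emph{On the measure of maximal entropy for finite horizon Sinai billiard maps}, J. Amer. Math. Soc. \textbf{33} (2020), 381--449.

\bibitem[Bu05]{Bu05} J.~Buzzi, \emph{Subshifts of quasi-finite type}, Invent. Math. \textbf{159} (2005), 369--406.

\bibitem[Bu09]{Bu09} J.~Buzzi, \emph{Maximal entropy measures for piecewise affine surface homeomorphisms}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 1723--1763.

\bibitem[Ca]{Ca} J.~Carrand, \emph{A direct proof of the existence of MME for finite horizon Sinai billiards}, arXiv:2403.13626.

\bibitem[C01]{C01} N.~Chernov, \emph{Sinai billiards under small external forces}, Ann. Henri Poincar\'e \textbf{2} (2001), 197--236.

\bibitem[CM06]{CM06} N.~Chernov and R.~Markarian, \emph{Chaotic Billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

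\bibitem[Cl18]{Cl18} V.~Climenhaga, \emph{Specification and towers in shift spaces}, Comm. Math. Phys. \textbf{364} (2018), 441--504.

\bibitem[CD26]{CD26} V.~Climenhaga and J.~Day, \emph{Every finite horizon Sinai billiard map has a unique measure of maximal entropy}, arXiv:2604.25881.

\bibitem[DK]{DK} M.~F. Demers and A.~Korepanov, \emph{Rates of mixing for the measure of maximal entropy of dispersing billiard maps}, Proc. Lond. Math. Soc. \textbf{128} (2024); arXiv:2204.04684.

\bibitem[DL26]{DL26} M.~F. Demers and C.~Liverani, \emph{Recent progress in the application of transfer operators to dispersing billiards}, arXiv:2606.10155.

\bibitem[Gu70]{Gu70} B.~M. Gurevich, \emph{Shift entropy and Markov measures in the space of paths of a countable graph}, Dokl. Akad. Nauk SSSR \textbf{192} (1970), 963--965.

\bibitem[Ha93]{Ha93} K.~T. Hansen, \emph{Symbolic dynamics. I. Finite dispersive billiards}, Nonlinearity \textbf{6} (1993), 753--769.

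\bibitem[Ho79]{Ho79} F.~Hofbauer, \emph{On intrinsic ergodicity of piecewise monotonic transformations with positive entropy}, Israel J. Math. \textbf{34} (1979), 213--237.

\bibitem[K18]{K18} A.~Korepanov, \emph{Rates in almost sure invariance principle for dynamical systems with some hyperbolicity}, Comm. Math. Phys. \textbf{363} (2018), 173--190.

\bibitem[Si70]{Si70} Ya.~G. Sinai, \emph{Dynamical systems with elastic reflections}, Russian Math. Surveys \textbf{25} (1970), 137--189.

\bibitem[Y98]{Y98} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. \textbf{147} (1998), 585--650.

\end{thebibliography}

\end{document}
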